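\documentclass[11pt,a4paper]{amsart}
\usepackage[centering,margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\Gal}{Gal}
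\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{Diophantine stability in a positive proportion of abelian extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A/\Q$ be an abelian variety with finite $2^\infty$-Selmer group, for instance a modular abelian variety of analytic rank $0$. For every finite abelian group $G$, we prove that $A(F)$ is finite for a positive proportion of the $G$-extensions $F/\Q$, ordered by discriminant. Fischer and Nordentoft had constructed a density zero set of such fields when $A$ is modular and $|G|$ has only large prime factors. In the modular case we also prove that $L(A/F,1)\neq0$ for a positive proportion of $F$. This follows from a simultaneous non-vanishing theorem for twists of newforms of even weight, which needs no hypothesis on the residual representations.
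\end{abstract}
\maketitle

\section{Introduction}
Following Mazur and Rubin \cite{MR}, one calls an abelian variety $A/\Q$ \emph{Diophantine stable} for a number field $F$ when $A(F)=A(\Q)$. We study how often this happens when $A$ has rank $0$ and $F$ has a prescribed abelian Galois group. For a non-trivial finite abelian group $G$, let $\mathcal F_G(X)$ be the set of Galois extensions $F/\Q$ with group $G$ and $|\disc F|\le X$. If $p$ is the least prime dividing $|G|$, then by Wright \cite{Wr}
\begin{equation}\label{eq:wright}
|\mathcal F_G(X)|\sim c(G)X^{a(G)}(\log X)^{b(G)-1},\qquad a(G)=\frac{p}{(p-1)|G|},\quad b(G)=\frac{|G[p]|-1}{p-1},
\end{equation}
with $c(G)>0$.

Suppose that $A$ is \emph{modular}, that is, a quotient of some $J_1(N)$, and that $L(A,1)\ne0$. Fischer and Nordentoft \cite[Theorem 1.1]{FN} showed that $A(F)$ is finite for $\gg X^{a(G)}/(\log X)^\kappa$ fields $F\in\mathcal F_G(X)$, for some $\kappa<1$, provided that every prime factor of $|G|$ is large in terms of $A$. We remove the condition on $G$, replace modularity by a weaker algebraic hypothesis, and obtain the true order of magnitude.

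\begin{theorem}\label{thm:main}
Let $A/\Q$ be an abelian variety whose $2^\infty$-Selmer group over $\Q$ is finite, and let $G$ be any non-trivial finite abelian group. Then
\[
|\{F\in\mathcal F_G(X)\mid A(F)=A(\Q)\}|\asymp X^{a(G)}(\log X)^{b(G)-1},\qquad X\to\infty .
\]
In particular, $A(F)$ is finite for a positive proportion of all $G$-extensions $F/\Q$.
\end{theorem}

By Kato \cite[Corollary 14.3]{Ka}, the hypothesis holds for modular abelian varieties of analytic rank $0$. For these we can also keep the analytic rank equal to $0$.

\begin{theorem}\label{thm:modular}
Let $A/\Q$ be a modular abelian variety with $L(A,1)\neq0$, and let $G$ be any non-trivial finite abelian group. Then
\[
|\{F\in\mathcal F_G(X)\mid L(A/F,1)\ne0\text{ and }A(F)=A(\Q)\}|\gg|\mathcal F_G(X)|,\qquad X\to\infty .
\]
\end{theorem}

\begin{remark}
The proportions we obtain are not explicit. They cannot equal $1$ in general: if $A$ is an elliptic curve and $G=\Z/2$, the root number forces $L(A/F,1)=0$ for a positive proportion of $F$.
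\end{remark}

The fields constructed in \cite{MR} and \cite{FN} ramify only at primes satisfying a Frobenius condition, and so have density zero. Smith \cite{Sm1,Sm2,Sm3} has determined the distribution of Selmer groups in twist families of prime degree, under conditions on the torsion modules in general and without conditions for quadratic twists of elliptic curves over $\Q$. Together with the $2$-converse theorem announced by OpenAI \cite{OA} (see also Burungale--Tian \cite{BT}), his work gives Theorem \ref{thm:modular} when $G=\Z/2$ and $A$ is a product of elliptic curves; see Diaconu \cite{Di}.

\subsection{Non-vanishing of $L$-functions}
Theorem \ref{thm:modular} comes from the following result, in which levels and nebentypus characters are arbitrary and complex multiplication is allowed.

\begin{theorem}\label{thm:L}
Let $f_1,\dots,f_n$ be holomorphic newforms of even weights $k_1,\dots,k_n$ with $L(f_i,k_i/2)\neq0$ for all $i$.
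\begin{enumerate}[(i)]
\item For every non-trivial finite abelian group $G$, a positive proportion of the fields $F\in\mathcal F_G(X)$ satisfy $\prod_iL(f_i,\chi,k_i/2)\ne0$ for all characters $\chi$ of $\Gal(F/\Q)$. One may also require any given finite set of places to split completely in $F$.
\item For every $d\ge2$, there are $\gg X$ primitive Dirichlet characters $\chi$ of order $d$ and conductor at most $X$ with $\prod_iL(f_i,\chi,k_i/2)\ne0$.
\end{enumerate}
\end{theorem}

For prime $d$, the count in (ii) is a positive proportion. The bound $X/(\log X)^\kappa$ was proved in \cite[Theorem 1.3]{FN} when $d$ has a sufficiently large prime factor, following Fearnley--Kisilevsky--Kuwata \cite{FKK} and Kriz--Nordentoft \cite{KN}.

\subsection{Proof strategy}
The horizontal $p$-adic $L$-functions of \cite{KN,FN} see only characters ramified at \emph{orderly} primes, those whose Euler factors are $p$-adic units. Such primes may not exist for small $p$, and they never suffice for a positive proportion. We therefore separate the problem into two parts.

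In Section \ref{sec:regular} we show that almost all twists of order $p$ have trivial Selmer group, except that dimension $1$ can occur for symplectic representations when $p=2$. The framework is Smith's \cite{Sm1}: one varies a few primes of the conductor in a grid and compares Cassels--Tate pairings on cubes. Without residual hypotheses, the variation that we need can occur one $2$-adic digit deeper than usual. We reach it by comparing four Selmer classes, belonging to four different twists, whose ramification forms a parallelogram.

In Section \ref{sec:measures} we build two horizontal measures that involve all primes. The first detects the parity of the Selmer rank. The second is the ratio of Kato's zeta element to a basis of the determinant of Galois cohomology. Where it is non-zero, a trivial Selmer group forces a non-zero $L$-value. The use of this ratio in twist families, with the cyclotomic variable making the Euler factors invertible, is taken from \cite{OA,BT}, which treat quadratic twists of elliptic curves. We prove its integrality for all newforms and all $p$ by deforming to a generic matrix.

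A non-zero horizontal measure is non-zero on a set of positive density \cite{KN}, and such a set meets the density one set of Section \ref{sec:regular} in positive density. An induction on $G$ modelled on \cite{FN} then finishes the proof.

\subsection*{Notation}
We fix a prime $p$, an embedding $\overline\Q\subset\overline\Q_p$ and a primitive $p$th root of unity $\zeta$. The coefficient field $E/\Q_p$ is finite and is enlarged when needed; it has integers $O$, uniformizer $\varpi$ and residue field $\F$. The letters $S\subset\Sigma$ denote finite sets of places containing $p$ and $\infty$. We write $G_S$ for the Galois group of the maximal extension of $\Q$ unramified outside $S$, and $I_v\subset G_v$ for inertia and decomposition groups. A homomorphism on $G_\Q$ is \emph{trivial at $S$} if it kills $G_v$ for all $v\in S$. Averages are denoted by $\E$.

\section{Regular twists}\label{sec:regular}

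\subsection{Definitions and a first reduction}
Call an absolutely irreducible $E$-representation $V$ of $G_S$ \emph{balanced} if the following hold:
\begin{itemize}
\item $V$ is de Rham at $p$;
\item no finite order twist of $V$ or $V^*(1)$ has non-zero $G_\ell$-invariants, for any prime $\ell$;
\item $\dim H^1_f(G_p,V)=\dim V^{G_\infty}=\frac12\dim V$.
\end{itemize}
Twists of $V$ by even characters of finite order are again balanced. Let $H^1_f(V)$ be the Bloch--Kato Selmer group \cite{BK}, and $H^1_0(V)$ the subspace of classes trivial at $p$. For balanced $V$, all local cohomology at $v\ne p$ vanishes in positive degrees. Poitou--Tate duality and the Euler characteristic formula give
\begin{equation}\label{eq:PT}
\begin{gathered}
\dim H^1_f(V)=\dim H^1_f(V^*(1)),\qquad H^2(G_S,V)\cong H^1_0(V^*(1))^*,\\
\dim H^1(G_S,V)=\tfrac12\dim V+\dim H^2(G_S,V).
\end{gathered}
\end{equation}
We call $V$ \emph{symplectic} if it has a perfect equivariant alternating pairing with values in $E(1)$.

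\begin{definition}
A balanced representation $V$ is \emph{regular} if either $H^1_f(V)=0$, or else $p=2$, $V$ is symplectic, $\dim H^1_f(V)=1$ and $H^1_0(V)=0$.
\end{definition}

Fix $r\ge1$, a Galois number field $K_0\supset\Q(\mu_p)$ and a large number $\ell_0$. Let $\cH_r$ be the group of homomorphisms $\phi:G_\Q\to(\Z/p)^r$ that are trivial at $S$ and ramified only at primes $\ell>\ell_0$ splitting completely in $K_0$. Let $\cH_r(X)$ consist of those of conductor at most $X$. Triviality at $S$ is a condition of finite index, so Wirsing's theorem gives
\begin{equation}\label{eq:count}
|\cH_r(X)|\asymp X(\log X)^{b-1},\qquad b=(p^r-1)/[K_0:\Q].
\end{equation}
Fix a non-trivial character $\alpha$ of $(\Z/p)^r$. A property holds for \emph{almost all $\chi$} if it holds for $\chi=\alpha\circ\phi$ for all but $o(|\cH_r(X)|)$ elements $\phi\in\cH_r(X)$.

\begin{theorem}\label{thm:regular}
If $V$ is balanced and $\ell_0$ is large enough, then $V\otimes\chi$ is regular for almost all $\chi$.
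\end{theorem}

Put $\cO=\Z_p[\zeta]$ and $\pi=1-\zeta$, and let a bar on $\cO$ denote the involution $\zeta\mapsto\zeta^{-1}$. A \emph{polarized lattice} consists of:
\begin{itemize}
\item a free $\cO$-module $T$ of finite rank with a continuous action of $G_S$;
\item an equivariant sesquilinear form $B:T\times T\to\cO(1)$, non-zero modulo $\pi$, with $B(y,x)=\epsilon\overline{B(x,y)}$, where $\epsilon=\pm1$, and $\epsilon=1$ if $p=2$;
\item for $v\in S$, subspaces $\cL_v\subset H^1(G_v,T[1/p])$ on which the cup product by $B$ vanishes.
\end{itemize}
Let $Z_v\subset Z^1(G_v,T)$ be the preimage of $\cL_v$. It is a saturated submodule, and the cup product of any two of its elements is zero in $H^2(G_v,\cO(1))$, as this group is torsion-free.

Let $\chi$ have order $p$ and be trivial at $S$. A cocycle $z$ with values in $(T/\pi^j)\otimes\chi$ defines an affine action $g*x=\chi(g)gx+z(g)$. A \emph{solution of level $j\le\infty$} is such a cocycle, unramified outside $S$ and $\cond\chi$ and restricting into $Z_v/\pi^j$ for $v\in S$, together with a fixed point $P_\ell\in T/\pi^j$ of $G_\ell$ for each $\ell\mid\cond\chi$. The solutions form a group $Z_j(\chi)$.

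The reduction of a solution modulo $\pi$ is its \emph{pattern} $(c,P)$. Here $c$ lies in the finite group $Z^1(G_S,\bar T)$, where $\bar T=T/\pi$. Let $T_c$ be the module $\bar T\oplus\F_p$ with action $g(x,a)=(gx+ac(g),a)$, and put $P^+_\ell=(P_\ell,1)\in T_c$. The pattern is \emph{primitive} if the $P_\ell^+$ generate $T_c$ as a Galois module.

\begin{proposition}\label{prop:lattice}
Fix a polarized lattice and let $\ell_0$ be large enough. For almost all $\chi$, no solution of level $\infty$ has primitive pattern.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:regular} assuming Proposition \ref{prop:lattice}]
Regard $W=V\oplus V^*(1)$ as a semisimple representation over $\Q_p(\zeta)$, with $\zeta$ acting as $\zeta^{-1}$ on the second summand. Thus $W\otimes\chi=(V\otimes\chi)\oplus(V\otimes\chi)^*(1)$. Let $x,y$ be non-zero classes in $H^1$ of these two summands, unramified outside $S$ and $\cond\chi$. Suppose that either (a) both are Selmer classes, or (b) $x$ is trivial at $p$.

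A cocycle representing $(x,y)$ gives an affine action on $W$. For $\ell\mid\cond\chi$ we have $H^1(G_\ell,W\otimes\chi)=0$, so $G_\ell$ has a fixed point $P_\ell$. Move the origin to one of these points, and let $T$ be the $\cO$-span of all the points $g*P_\ell$. It is a Galois stable lattice in a direct summand $W'$ of $W$, and the cocycle takes values in it. Put $\cL_p=H^1_f(G_p,W')$ in case (a) and $\cL_p=H^1(G_p,W'\cap V^*(1))$ in case (b). We obtain a solution of level $\infty$ with primitive pattern.

Only finitely many isomorphism classes of pairs $(T,\cL_p)$ arise. For $T$ this is the Jordan--Zassenhaus theorem. For $\cL_p$, note that the subrepresentations of $T[1/p]$ form finitely many compact homogeneous spaces under $\Aut(T[1/p])$, on which the open subgroup $\Aut(T)$ has finitely many orbits. So, for almost all $\chi$, no pair arising from $\chi$ admits a polarization.

For a $\Q_p(\zeta)$-linear map $t:E\to\Q_p(\zeta)$, the space $\cL_p$ is isotropic for the form
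\[
((u,v),(u',v'))\mapsto t\langle u,v'\rangle+\epsilon\,\overline{t\langle u',v\rangle}.
\]
If this form is non-zero on $W'$, and $\epsilon=1$ in case $p=2$, then scaling by a power of $\zeta-\zeta^{-1}$ (or of $2$) gives a polarization. The space $EW'$ surjects onto $V$ and onto $V^*(1)$. For odd $p$, some choice of $t$ and $\epsilon$ therefore works, and \eqref{eq:PT} gives $H^1_f(V\otimes\chi)=0$ for almost all $\chi$.

For $p=2$ and almost all $\chi$, we find that $\langle u,v'\rangle+\langle u',v\rangle$ vanishes on $EW'$. So $EW'$ is the graph of an isomorphism $V\cong V^*(1)$ which makes $V$ symplectic and carries $x$ to $y$. Such an isomorphism is unique up to scalars. Case (a) now shows that $\dim H^1_f(V\otimes\chi)\le1$, with equality only if $V$ is symplectic. In that case, if $0\ne x\in H^1_0(V\otimes\chi)$, then by \eqref{eq:PT} we can choose $y$ not proportional to $x$, contradicting case (b).
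\end{proof}

The rest of this section proves Proposition \ref{prop:lattice}.

\subsection{Boxes of characters}
Lift each $c\in Z^1(G_S,\bar T)$ to a normalized cochain $\tilde c:G_S\to T/\pi^2$. Given a solution of level $2$ above $c$, write $\chi=\zeta^\psi$ and $z=\tilde c+\pi(y'-\psi c)$. The cocycle relation for $z$ says that the $T_c$-valued cochain $y=(y',\psi)$ has coboundary
\begin{equation}\label{eq:y}
\delta y=(-\pi^{-1}\delta\tilde c,0),
\end{equation}
which does not depend on $\chi$.

Let $\mathcal M$ be the finite set of quotients of the modules $T_c$ and their Cartier duals $M^\vee$. Choose $S'\supset S$, containing the primes ramified in $K_0$, such that for $M\in\mathcal M$ every class in $H^1(G_{S'},M)$ that is locally trivial on $S'$ is locally trivial everywhere. Take $\ell_0$ larger than the primes in $S'$. Let $L\supset K_0$ be a Galois number field, unramified outside $S'$, containing the $p$th roots of $-1$ and of the primes in $S$. We take $L$ so large that the following factor through $\Gal(L/\Q)$: the actions on $T/\pi^2$ and on each $M\in\mathcal M$, the cocycles in $Z^1(G_{S'},M)$, and the finitely many cochains $y_0$ on $G_{S'}$ satisfying \eqref{eq:y}.

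For a prime $\fl$ of $L$ above a prime $\ell>\ell_0$ that splits completely in $K_0$, fix a place of $\overline\Q$ above it. Choose there a Frobenius $\sigma_\fl$ and a generator $\tau_\fl$ of tame inertia with $\tau_\fl(\ell^{1/p})=\zeta\ell^{1/p}$. The image of $\sigma_\fl$ in $\Gal(L/K_0)$ is the \emph{type} of $\fl$. Let $\chi_\fl$ be the character of order $p$ and conductor $\ell$ with $\chi_\fl(\tau_\fl)=\zeta$. Its restrictions to the $G_v$, $v\in S$, are given by power residue symbols. They depend only on the type, and are trivial for type $1$.

Let $M\in\mathcal M$ and $u\in M^{\sigma_\fl}$. By Poitou--Tate duality and the choice of $S'$, there is a cocycle $c_{\fl,u}$, unramified outside $S'\cup\{\ell\}$, with $c_{\fl,u}(\tau_\fl)=u$. By the choice of $L$, its local classes on $S'$ can be taken to depend only on $u$ and the type of $\fl$. Identify $\mu_p$ with $\F_p$ using $\zeta$. For $\ell'\neq\ell$ and $v\in(M^\vee)^{\sigma_{\fl'}}$, global reciprocity gives
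\begin{equation}\label{eq:rec}
\langle c_{\fl,u}(\sigma_{\fl'}),v\rangle=\langle u,c_{\fl',v}(\sigma_\fl)\rangle+\text{constant},
\end{equation}
where the constant depends only on $u$, $v$ and the two types.

Put $\omega=\log\log X$. A \emph{box} is a product $\cS_1\times\dots\times\cS_n$ of sets of primes of $L$, called \emph{slots}, whose points we identify with the characters $\chi=\prod_i\chi_{\fl_i}$. These characters must be trivial at $S$, and the following must hold for certain positive constants $C_0,c_0,\vartheta,\kappa_1,\kappa_2$.
\begin{enumerate}[(B1)]
\item We have $n\le C_0\omega$, and distinct slots lie above disjoint sets of rational primes. A slot is either \emph{tiny}, consisting of one prime, of type $\sigma_i$, above some $\ell\le(\log X)^{\kappa_1}$, or it consists of all primes of a given type $\sigma_i$ above an interval $(t_i,(1+\omega^{-2})t_i]$, with $(\log X)^{\kappa_1}\le t_i\le X$.
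\item The product of the rational primes below the tiny slots is at most $(\log X)^{\kappa_2}$.
\item Call a slot \emph{huge} if $t_i\ge\exp((\log X)^\vartheta)$. At least $c_0\omega$ slots are huge of type $1$, and at most $c_0\omega/2$ slots are not huge.
\end{enumerate}

Pick $\phi\in\cH_r(X)$ at random, and write $\chi=\prod\chi_{\fl_i}$, with each $\fl_i$ chosen uniformly among the possible primes. Cut $((\log X)^{\kappa_1},\infty)$ into intervals of ratio $1+\omega^{-2}$. Let each non-tiny $\fl_i$ vary with its type and interval fixed, keeping fixed $\phi(\tau_{\fl_i})$ and the other ramification of $\phi$. This covers $\cH_r(X)$ by disjoint products lying over $\cH_r(2X)$, each carrying a uniform measure.

These products are boxes with probability $1-O(\kappa_1/\kappa_2)-o(1)$, for suitable $C_0,c_0,\vartheta$ independent of $\kappa_1,\kappa_2$. To see this, compare \eqref{eq:count} with the standard bound \cite{HR}
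\[
\sum_{q\le X}g(q)\ll\frac{X}{\log X}\exp\Big(\sum_{\ell\le X}\frac{g(\ell)}{\ell}\Big)
\]
for multiplicative $g\ge0$, supported on squarefree integers and bounded on primes. Inserting a weight $2^{\pm1}$ at each prime of the relevant kind gives the bounds on the numbers of slots. The same estimate shows that two primes share an interval with probability $O(\omega^{-2})$, and that the logarithm of the product in (B2) has mean $O(\kappa_1\omega)$.

It therefore suffices to prove that, for a suitable $\kappa_1$ and every $\kappa_2$, a proportion $o(1)$ of each box is exceptional in Proposition \ref{prop:lattice}. Call a quantity \emph{negligible} if it is $O(e^{-C\omega})$, where $C$ can be made as large as we wish by increasing $\kappa_1$. By the Chebotarev density theorem, $|\cS_i|\gg t_i/(\log X)^2$ for non-tiny slots. Put $K_i=L^{\langle\sigma_i\rangle}$ for $1\le i\le n$.

\begin{lemma}\label{lem:sums}
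\begin{enumerate}[(a)]
\item Let $x,y\geq2$, and let $K$ be a number field of degree at most $\nu$. Let $\lambda$ run over at most $y$ distinct finite order characters of $G_K$ with $|\disc K|\,\mathrm N(\cond\lambda)\le y^\nu$. There are $c,C>0$, depending only on $\nu$, such that for $|\beta_{\mathfrak p}|\le1$,
\[
\sum_\lambda\Big|\sum_{\mathrm N\mathfrak p\le x}\beta_{\mathfrak p}\lambda(\mathfrak p)\Big|\ll_\nu xy(\log xy)^C\min(x,y)^{-c}.
\]
\item Let $\cS_i$ be huge, and let $\lambda$ be a character of $G_{K_i}$, non-trivial on $G_L$, with $\mathrm N(\cond\lambda)\le(\log X)^{O(1)}$. Then $\E_{\fl\in\cS_i}\lambda(\sigma_\fl)\ll_C(\log X)^{-C}$ for every $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $Z\ge y^{C'}$, with $C'$ large in terms of $\nu$. The sum $\sum_\fa\lambda\bar\lambda'(\fa)e^{-\mathrm N\fa/Z}$ is $O(Z/y)$ for $\lambda\ne\lambda'$ by the convexity bound, and is $O(Z(\log Z)^\nu)$ for $\lambda=\lambda'$. By duality,
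\[
\sum_\lambda\Big|\sum_{\mathrm N\fa\le Z}a_\fa\lambda(\fa)\Big|^2\ll Z(\log Z)^\nu\sum_\fa|a_\fa|^2 .
\]
Apply this to the $k$th power of the sum over primes, with $k$ minimal such that $Z=x^k\ge y^{C'}$. Then $\sum|a_\fa|^2\le k!(\nu x)^k$. H\"older's inequality gives the bound $xy^{1-1/(2k)}(\log xy)^{O(1)}$, and $y^{1/(2k)}\ge\min(x,y)^c$.

(b) The elements of $\cS_i$ correspond to degree one primes of $K_i$ with Artin symbol $\sigma_i$ in the cyclic extension $L/K_i$. Detect this condition with characters and apply the Siegel--Walfisz theorem for the fixed field $K_i$ \cite{Go}.
\end{proof}

\subsection{Solutions of level two}
Declare a bounded number of huge slots of type $1$ to be \emph{special}, and call the other slots \emph{ordinary}. After subdividing, each special slot contains exactly one prime above each rational prime under it. We write a point of the box as $(s,o)$, with $s$ the special and $o$ the ordinary coordinates.

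Index the entries of a pattern by the slots. Since $P_i^+$ is fixed by $\sigma_i$, there are at most $\Pi=\prod_i|\bar T^{\sigma_i}|=e^{O(\omega)}$ possible patterns for each $c$. A pattern is \emph{spread} if the $P_i^+$ at the ordinary huge slots generate $T_c$. Let $U(\chi)$ be the group of patterns of elements of $Z_2(\chi)$. The next proof uses the linked variables of Heath-Brown \cite{HB}.

\begin{lemma}\label{lem:first}
There is a constant $C_1$, independent of the special slots, such that the following hold.
\begin{enumerate}[(a)]
\item For every spread pattern, $\Pr_o\big((c,P)\in U(\chi)\big)\le C_1/\Pi+\mathrm{err}(s)$, where $0\le\mathrm{err}\le1$ and $\E_s\,\mathrm{err}(s)$ is negligible.
\item For $D\geq1$, the probability that $|U(\chi)|>D$ and $U(\chi)$ contains a spread pattern is at most $C_1/D+o(1)$.
\item With probability $1-o(1)$, every primitive pattern in $U(\chi)$ is spread.
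\end{enumerate}
\end{lemma}

\begin{proof}
Take a solution of level $2$ with pattern $(c,P)$. The fixed point condition for $\tau_{\fl_i}$ says that $y(\tau_{\fl_i})=P_i^+$. Hence $y=y_0+\sum_jc_{\fl_j,P_j^+}$ for one of the finitely many $y_0$. Let $V_i\subset T_c^\vee$ be the space of vectors fixed by $\sigma_i$ and orthogonal to $P_i^+$, so that $|V_i|=|\bar T^{\sigma_i}|$. The fixed point condition for $\sigma_{\fl_i}$ implies
\begin{equation}\label{eq:local}
\Big\langle y_0(\sigma_{\fl_i})+\sum_jc_{\fl_j,P_j^+}(\sigma_{\fl_i}),\,v\Big\rangle=a_i(v)\qquad(v\in V_i).
\end{equation}
Here $a_i$ is a linear form depending only on $c$, $P_i$ and $\sigma_i$, and it vanishes if $\sigma_i=1$.

(a) Fix $y_0$, and a set $J$ of at most $\dim T_c$ ordinary huge slots whose $P_j^+$ generate $T_c$. Expand the indicator function of \eqref{eq:local} in additive characters indexed by $(v_i)\in\prod V_i$.

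First consider only the conditions at the tiny slots. By \eqref{eq:rec}, the phase depends on $\fl_j$, for $j\in J$, through the value at $\sigma_{\fl_j}$ of the homomorphism $\langle P_j^+,\sum_{i\text{ tiny}}c_{\fl_i,v_i}\rangle$ on $G_{K_j}$. Its value on $g\tau_{\fl_i}g^{-1}$ is $\langle P_j^+,gv_i\rangle$. If some $v_i\neq0$, this is non-zero for some $g$ and some $j\in J$. By Lemma \ref{lem:sums}(b), the tiny conditions hold with probability $\prod_{i\text{ tiny}}|V_i|^{-1}$ up to a negligible error, for every $s$.

Now multiply their indicator function by the expansion of the other conditions. For a non-tiny $i\notin J$ and $j\in J$, the part of the phase involving both $\fl_i$ and $\fl_j$ is, by \eqref{eq:rec} and up to a constant, the value at $\sigma_{\fl_i}$ of the homomorphism
\[
\langle c_{\fl_j,P_j^+},v_i\rangle+\langle P_i^+,c_{\fl_j,v_j}\rangle:\ G_{K_i}\to\F_p .
\]
It is ramified above $\ell_j$ unless
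\begin{equation}\label{eq:unlinked}
\langle gP_j^+,v_i\rangle+\langle P_i^+,gv_j\rangle=0\qquad\text{for all }g\in G_\Q .
\end{equation}
If \eqref{eq:unlinked} fails, each homomorphism arises from boundedly many $\fl_j$. By Lemma \ref{lem:sums}(a), the average over $(\fl_i,\fl_j)$ is then negligible against arbitrary bounded functions of $\fl_i$ and of $\fl_j$. These terms go into $\mathrm{err}(s)$. If \eqref{eq:unlinked} holds for all such $i,j$, then $(v_j)_{j\in J}$ determines every non-tiny $v_i$. So $O(1)$ terms remain, each contributing at most $\Pi^{-1}$ plus a negligible error.

(b) By (a), the expected number of spread patterns in $U(\chi)$ is bounded. If one element of $U(\chi)$ is spread, so is every element with the same $c$ and the same entries on $J$. These elements form a coset of a subgroup of bounded index. Now apply Markov's inequality.

(c) Let $(c,P)\in U(\chi)$ be primitive but not spread. Then $T_c$ has a simple quotient $M$ in which the images $u_i$ of the $P_i^+$ vanish at all ordinary huge slots, but not at all slots. For each of the $n'\ge c_0\omega-O(1)$ ordinary huge slots $j$ of type $1$, we have $M^\vee\subset V_j$, and \eqref{eq:local} gives $\sum_ic_{\fl_i,u_i}(\sigma_{\fl_j})=0$.

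Expand these conditions in additive characters. If $u_i\ne0$ and $v_j\ne0$, then $\langle c_{\fl_i,u_i},v_j\rangle$ is ramified above $\ell_i$, since $M$ is simple. Apply Lemma \ref{lem:sums}(a) if $u_i\neq0$ for some non-tiny $i$, and Lemma \ref{lem:sums}(b) otherwise. The conditions thus hold with probability $|M|^{-n'}$, up to a negligible error. By (B3) there are only $O(|M|^{c_0\omega/2})$ choices for $(u_i)$.
\end{proof}

\subsection{A Cassels--Tate invariant}
Fix $d\ge6$ with $(-1)^d=\epsilon$. A \emph{weak solution} of level $d$ is defined like a solution of level $d$, except that at special slots the equation $\sigma_{\fl_i}*P_i=P_i$ is required only modulo $\pi^{d-1}$. We attach to a weak solution $\xi$ an invariant $\CT(\xi)\in\cO/2\pi^{d+1}$. It is a variant of the Cassels--Tate pairing of $\xi$ with itself (cf.\ \cite{MS}).

Let $\Sigma\supset S$ contain the primes dividing $\cond\chi$, with the decomposition groups chosen above. Consider the free $G_\Q$-set $\cX=G_\Q\times(\Sigma\sqcup\{\bullet\})$, with subsets $\cX_\bullet=G_\Q\times\{\bullet\}$ and $\cX_v=G_v\times\{v\}$. A $k$-cochain is a continuous function on $\cX^{k+1}$, not necessarily equivariant. We use the simplicial coboundary $\delta$ and the usual cup product, formed with $B$. Equivariant cochains compute the cohomology of $G_\Q$, and their restrictions to $\cX_v$ compute that of $G_v$.

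An equivariant cochain with values in $(\cO/\pi^j)(1)$ is \emph{admissible} if it factors through $G_\Sigma$ on $\cX_\bullet$, vanishes on $\cX_v$ for $v\in S$, and is \emph{unramified} on $\cX_v$, meaning that it factors through $G_v/I_v$, for $v\in\Sigma\setminus S$. Let $\theta$ be an admissible $3$-cocycle. Since $H^3(G_\Sigma,-)=H^3(G_\infty,-)$, we have $\theta=\delta\beta$, with $\beta$ equivariant and factoring through $G_\Sigma$ on $\cX_\bullet$. For $v\notin S$ write $\theta|_{\cX_v}=\delta\beta_v$ with $\beta_v$ unramified, and put $\beta_v=0$ for $v\in S$. Define
\[
\int\theta=\sum_{v\in\Sigma}\inv_v(\beta|_{\cX_v}-\beta_v)\in\cO/\pi^j .
\]
By global reciprocity this is well defined, and it vanishes on coboundaries of admissible cochains.

Given $\xi$, put $P_v=0$ for $v\in S\cup\{\bullet\}$, and choose $P_v$ arbitrarily at the other places of $\Sigma$ where $\chi$ is unramified. The coboundary of the $0$-cochain $(g,v)\mapsto g*P_v$ is an equivariant $1$-cocycle with values in $(T/\pi^d)\otimes\chi$. A \emph{lift} of $\xi$ is an equivariant lift $z$ of this cocycle to a $T\otimes\chi$-valued cochain which factors through $G_\Sigma$ on $\cX_\bullet$, lies in $Z_v$ on $\cX_v$ for $v\in S$, and is unramified on $\cX_v$ for the other $v\nmid\cond\chi$. Then $\delta z\equiv0\pmod{\pi^d}$, and $z\equiv0\pmod{\pi^{d-1}}$ on $\cX_v$ for $v\mid\cond\chi$. So $\delta z\cup z$ is an admissible cocycle modulo $2\pi^{d+1}$, and we set
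\[
\CT(\xi)=\int\delta z\cup z .
\]

\begin{lemma}\label{lem:CT}
The value $\CT(\xi)$ does not depend on the choices made. It is zero if $\xi$ is congruent modulo $\pi^2$ to a solution of level $d+2$.
\end{lemma}

\begin{proof}
Replacing $z$ by another lift $z+t$ adds $\delta(t\cup z)$ to the integrand. The cochain $t\cup z$ is admissible away from $S$, and its invariants on $S$ vanish by the isotropy of $Z_v$. Changing one of the arbitrary points $P_v$ adds $\delta x$ to $z$, for an equivariant $0$-cochain $x$. This adds the coboundary of the admissible cochain $\delta z\cup x$. Adding a place $v$ to $\Sigma$ with $P_v=0$ amounts to pulling back along $(g,v)\mapsto(g,\bullet)$, which preserves the integral.

If $z'$ is a lift of a solution of level $d+2$ and $z'\equiv z\pmod{\pi^2}$, then $\delta z\cup z\equiv\delta(z\cup z')\pmod{\pi^{d+2}}$. Again $z\cup z'$ is admissible away from $S$ and has zero invariants on $S$.
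\end{proof}

\subsection{Comparing four solutions}
Let $\Gamma_\Sigma$ be the Galois group over $\Q$ of the maximal pro-$p$ extension of $\Q(\bar T)$ unramified outside $\Sigma$. All our affine actions factor through such a group. Fix finitely many elements $g_k\in G_\Q$ generating $\Gamma_S$. By the Frattini argument, $\Gamma_\Sigma$ is generated by the $g_k$ and one inertia generator $\tau_v$ for each $v\in\Sigma\setminus S$. A weak solution is therefore determined by its \emph{coordinates}, namely the points $g_k*0$ and $P_i$. These lie in a group of order $e^{O(\omega)}$ which is the same throughout the box.

Choose $u,u'\in\bar T$ with $B(u,u')\neq0$ in $\F_p$. Take distinct special slots $a,a',b,b'$, and a set $I$ of $d-2$ further special slots with $t_j<t_a$ for $j\in I$. We let $s$ vary in the \emph{grid} $\prod_{j\in I\cup\{a,b\}}\cS_j$, the other special primes being fixed. Fix four ordinary points $o_1,\dots,o_4$ which, in each non-tiny slot, lie above four distinct rational primes. The character at $(s,o_i)$ factors as $\chi_s\chi_i$. Fix coordinate vectors $\xi_1,\dots,\xi_4$ with patterns
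\begin{equation}\label{eq:para}
(c,P),\quad(c,P+H),\quad(c,P+H'),\quad(c,P+H+H'),
\end{equation}
where $H$ has entries $u,-u$ at $a,a'$, where $H'$ has entries $u',-u'$ at $b,b'$, and all other entries are zero. When $\xi_i$ is a weak solution for $\chi_s\chi_i$, write $\CT_i(s)$ for its invariant, and put
\[
\Psi=\CT_1-\CT_2-\CT_3+\CT_4 .
\]

Let $\Sigma$ consist of $S$ and all the primes that occur. Lift the coordinates to $T$. For $v\in\Sigma\setminus S$, let $P_{i,v}$ be the coordinate of $\xi_i$ at the slot of $v$, whether or not $\chi_s\chi_i$ ramifies at $v$. Let $\widetilde\Gamma\to\Gamma_\Sigma$ be the free profinite group on the generators above, and fix lifts $\tilde\sigma_v$ of the Frobenius elements. For every $s$ and $i$, there is an affine action of $\widetilde\Gamma$ on $T\otimes\chi_s\chi_i$ in which $g_k*0$ is as prescribed by $\xi_i$ and $\tau_v$ fixes $P_{i,v}$. For a slot $j$, define the \emph{defect}
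\[
\rho_{i,j}(s)=\tilde\sigma_{\fl_j}*P_{i,j}-P_{i,j}.
\]

Say that a function from the grid to a finite abelian group has \emph{low order} if it is a sum of functions each of which omits one of the $d$ variables. Call a subset of the grid \emph{closed} if it is the common zero set of such functions. For fixed $\gamma\in\widetilde\Gamma$ and $x\in T$, the point $\gamma*x$ is, to any given precision, a polynomial in the quantities $\chi_{\fl_j}(g)-1$. Each of these is divisible by $\pi$ and depends on one variable. So modulo $\pi^e$ the point $\gamma*x$ is a sum of functions of fewer than $e$ variables.

It follows that \emph{the set where a given coordinate vector is a weak solution is closed}. Indeed, the conditions are that the kernel of $\widetilde\Gamma\to\Gamma_\Sigma$ acts trivially modulo $\pi^d$, that the conditions on $S$ hold, and that the defects vanish. At a slot of the grid the element $\tilde\sigma_{\fl_j}$ brings in one more variable, but there the modulus is only $\pi^{d-1}$. Membership of $Z_2(\chi)$ is a closed condition for the same reason.

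A \emph{cube} is given by two primes $\fl_j^0,\fl_j^1$ in each slot of the grid. We label its vertices by $s\in\{0,1\}^d$, and put $\nabla f=\sum_s(-1)^{d-|s|}f(s)$.

\begin{lemma}\label{lem:cube}
Put $\Phi=B(\rho_{2,b}-\rho_{1,b},u')\bmod\pi^d$, for a fixed lift of $u'$ to $T$. Suppose that $\xi_1,\dots,\xi_4$ are weak solutions at every vertex of a cube, and that their restrictions to $G_v$, for $v\in S$, do not depend on the vertex. Then $\nabla\Psi=2\pi\varsigma\,\nabla\Phi$, where $\varsigma$ is a unit independent of the cube.
\end{lemma}

\begin{proof}
We may assume that $\fl_j^0\ne\fl_j^1$ for all $j$, since otherwise both sides vanish.

\emph{Step 1: gluing.} Let $\mathcal R=\cO[\pi s_1,\dots,\pi s_d]$, a ring of functions on $\{0,1\}^d$. It contains $s\mapsto\chi_s(g)$ and all functions divisible by $\pi^d$. The functional $\tr=\pi^{-d}\nabla$ is integral on $\mathcal R$. Put $N=T\otimes\mathcal R$, with action twisted by $\chi_s$, and $\bB=\tr\circ B$. As $\bar\pi/\pi\equiv-1$ and $(-1)^d=\epsilon$, the form $\bB$ is symmetric modulo $\pi$. For $p=2$ it is symmetric, and $Q(x)=\frac12\bB(x,x)$ is integral because the square of each monomial $\prod_{j\in J}2s_j$ has even trace.

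The module $\widetilde N=\{(x_i)\in N^4\mid x_1-x_2-x_3+x_4\in\pi N\}$ is stable when the $i$th factor is twisted by $\chi_i$. It contains the coordinates by \eqref{eq:para}, so it is stable under the affine action. We can therefore choose lifts $z_{i,s}$ of our weak solutions such that $(z_1,\dots,z_4)$ takes values in $\widetilde N$ and:
\begin{itemize}
\item on $\cX_v$ with $v\in S$, each $z_{i,s}$ is independent of $s$;
\item on $\cX_v$ with $v\notin S$, the value $z_i(1,g)$ depends only on $gI_v$, and $z_i=0$ if $\chi_i$ ramifies at $v$.
\end{itemize}
For the last requirement, note that the components in question are divisible by $\pi^d$ at every vertex. We can replace them by zero and compensate in one of the remaining components, if there is one. Write
\[
h=z_2-z_1,\qquad h'=z_3-z_1,\qquad z_4=z_1+h+h'+\pi h''.
\]

\emph{Step 2: symmetry.} Let $x,y$ be $N$-valued $1$-cochains whose coboundaries are divisible by $\pi^{d-1}$ at every vertex. Using subscripts for the arguments, put
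\[
[x,y]_{0123}=\bB(\delta x_{012},y_{23}),\qquad w(x,y)_{012}=\bB(x_{01},y_{12})-\bB(x_{02},\delta y_{012}).
\]
Expanding, and discarding the pairings of two coboundaries, which are divisible by $\pi^{d-2}$, gives
\begin{equation}\label{eq:w}
\delta w(x,y)\equiv[x,y]-[y,x]\pmod{2\pi}.
\end{equation}
For $p=2$, applying $Q$ to $x_{01}+x_{12}=x_{02}+\delta x_{012}$ and then polarizing gives
\begin{equation}\label{eq:Q}
w(x,x)\equiv\delta Q(x),\qquad w(x,y)+w(y,x)\equiv\delta\bB(x,y)\pmod2,
\end{equation}
where $Q(x)$ and $\bB(x,y)$ are formed pointwise. Let $\Theta=[z_1,z_1]-[z_2,z_2]-[z_3,z_3]+[z_4,z_4]$, taken modulo $2\pi$, so that $\nabla\Psi=\pi^d\int\Theta$. By \eqref{eq:w} we have $\Theta\equiv2[h,h']+\delta\Omega$, where
\[
\Omega=-w(h,h')\quad(p\text{ odd}),\qquad\Omega=-w(h,h')+2w(h'',z_4)\quad(p=2).
\]

For odd $p$, the cochain $\Omega$ is equivariant modulo $\pi$. For $p=2$, write $\chi_i=(-1)^{\psi_i}$. Its failure to be equivariant under $g$ is computed by substituting $z_i-2\psi_i(g)z_i$ for $z_i$. Modulo $4$ this changes $\Omega$ by $2\sum_i\psi_i(g)\Omega_i$, where
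\begin{align*}
\Omega_1&=w(z_1,h'+z_4)+w(h,z_1),&\Omega_2&=w(z_2,h'+z_4),\\
\Omega_3&=w(z_3,z_4)+w(h,z_3),&\Omega_4&=w(z_4,z_4).
\end{align*}
Modulo $2$ we have $h'+z_4\equiv z_2\equiv z_1+h$ and $z_4\equiv z_3+h$. So \eqref{eq:Q} gives $\Omega_i\equiv\delta\gamma_i$, with $\gamma_i=Q(z_i)$ for $i=2,4$ and $\gamma_i=Q(z_i)+\bB(z_i,h)$ for $i=1,3$. Each $\gamma_i$ is invariant modulo $2$. Regard $\psi_i$ as a $0$-cochain on $\cX$, and replace $\Omega$ by $\Omega+2\delta(\sum_i\psi_i\cup\gamma_i)$. The new $\Omega$ is equivariant modulo $4$ and has the same coboundary.

For every $p$, the cochain $\Omega$ is now admissible modulo $2\pi$. It factors through $G_\Sigma$ on $\cX_\bullet$. It vanishes on $\cX_v$ for $v\in S$, since $\tr$ kills constants. At an ordinary $v$ all the $z_i$ are unramified, and $\gamma_i=0$ if $\psi_i$ ramifies. At a special $v$ the $\chi_i$ are unramified; vertices where $\chi_s$ is unramified contribute unramified terms, and the other vertices contribute multiples of $\pi^{d-3}$. Therefore
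\[
\nabla\Psi=2\pi^d\int[h,h'],
\]
where the integral is taken modulo $\pi$.

\emph{Step 3: the main term.} Define a $\bar T$-valued equivariant $0$-cochain $x$ by $x(g,v)=gu'$ for $v$ in slot $b$, by $x(g,v)=-gu'$ for $v$ in slot $b'$, and by $x=0$ elsewhere. At each vertex we have $h'\equiv\delta x\pmod\pi$ and $\delta h\equiv0\pmod{\pi^d}$. Thus $[h,h']\equiv\delta\beta\pmod\pi$, where $\beta=\nabla(\pi^{-d}\delta h\cup x)$ is equivariant. The cochain $\beta$ vanishes on $\cX_\bullet$, and on $\cX_v$ unless $v$ is in slot $b$ or $b'$.

For such a $v$, the group $G_v$ acts trivially on $T/\pi^2$, and $x=\pm u'$ on $\cX_v$. Vertices where $\chi_s$ is unramified at $v$ contribute unramified cocycles. At the other vertices, write $\chi_s\chi_i=\zeta^\psi$ and $z_{i,s}(1,g)=\pi^{d-1}z^\circ(g)$. Then $z^\circ\bmod\pi$ is an unramified homomorphism, with value $\pi^{1-d}\rho_{i,j}(s)$ at Frobenius, where $j$ is the slot of $v$. Modulo $\pi$, the cocycle $\pi^{-d}\delta z_{i,s}$ is $-\psi\cup z^\circ$ plus an unramified cocycle. Since $\psi(\tau_v)=1$, the tame local pairing gives
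\[
\int[h,h']=\sum_v\inv_v\beta=\varsigma\pi^{1-d}\,\nabla B(\rho_{2,b}-\rho_{1,b}-\rho_{2,b'}+\rho_{1,b'},u')
\]
for a fixed unit $\varsigma$. The prime in slot $b'$ is fixed, so $\rho_{i,b'}\bmod\pi^d$ has low order and is killed by $\nabla$.
\end{proof}

Fix an additive character $\be$ of $\cO/2\pi^{d+1}$ which is non-trivial on $2\pi^d\cO$.

\begin{lemma}\label{lem:cancel}
If $\xi_1,\dots,\xi_4$ are weak solutions on a closed set $\mathcal C$, then
\[
\E_s\,1_{\mathcal C}(s)\,\be(\Psi(s))\ll\exp(-(\log X)^{\vartheta/2}).
\]
\end{lemma}

\begin{proof}
Split $\mathcal C$ into boundedly many closed sets on which the restrictions of the $\xi_i$ to the $G_v$, $v\in S$, are constant. Split the grid into boundedly many sets $\mathcal D$ on which $\chi_{\fl_j}(\sigma_{\fl_a})$ and $\chi_{\fl_j}(\sigma_{\fl_b})$ are constant for all $j\in I$.

Let $\|\cdot\|$ be the box norm on the grid: $\|f\|^{2^d}$ is the average over all cubes of the product of the values of $f$ at the vertices, conjugated when $|s|$ is odd. It bounds $|\E f|$, and it is unchanged by multiplication by a unimodular function omitting one variable. By Fourier expansion, the indicator function of a closed set is an average of products of such functions. So Lemma \ref{lem:cube} gives
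\[
|\E\,1_{\mathcal C\cap\mathcal D}\be(\Psi)|\le\|1_{\mathcal C\cap\mathcal D}\be(\Psi)\|=\|1_{\mathcal C\cap\mathcal D}\be(2\pi\varsigma\Phi)\|\le\|1_{\mathcal D}\be(2\pi\varsigma\Phi)\| .
\]

To estimate the last norm, fix the primes $\fl^0_j\neq\fl^1_j$ for $j\in I$. Degenerate cubes contribute only $O(\sum_j|\cS_j|^{-1})$. Let $K$ be the compositum of $L$ and the fields cut out by the $\chi_{\fl_j^1}/\chi_{\fl_j^0}$. In a cube contained in $\mathcal D$, the primes $\fa^0,\fa^1$ in slot $a$ and the primes $\fb$ in slot $b$ split completely in $K$. Form $\mathcal R_I$ and $\tr$ using only the directions in $I$, and put $\bar N=T\otimes\mathcal R_I/\pi$. The group $G_K$ acts trivially on $\bar N$.

Let $c_\fa:\widetilde\Gamma\to\bar N$ be the cocycle with value $u$ on $\tau_\fa$ and $0$ on the other generators. Fix $\fb$, and consider the affine actions for $i=1,2$ on $T\otimes\mathcal R_{I\cup\{a\}}/\pi$. They have the same linear part. Their translation parts agree on all generators except $\tau_{\fa^1}$ and $\tau_{\fa^0}$, where they differ by $\pi s_au$ and $-\pi s_au$. Hence the difference of $\Phi$ in the directions $I\cup\{a\}$ is
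\[
\pi^{d-1}\tr B\big((c_{\fa^1}-c_{\fa^0})(\tilde\sigma_\fb),u'\big).
\]

Let $Y\subset\cS_a$ be the set of primes that split completely in $K$. Call $\fa,\fa'\in Y$ equivalent if $c_\fa-c_{\fa'}$ factors through $\Gamma_\Sigma$. We claim that the number of classes is bounded. Let $\Sigma_0$ consist of $S$ and the primes below the $\fl_j^0,\fl_j^1$ with $j\in I$. Evaluation on the $\tau_\fa$ gives an exact sequence
\[
H^1(G_{\Sigma_0\cup Y},\bar N)\to\bigoplus_{\fa\in Y}\bar N\to H^2(G_{\Sigma_0},\bar N).
\]
The last group has bounded order, because $\bar N$ is filtered by $2^{d-2}$ copies of $\bar T$ and $|\Sigma_0|$ is bounded. For a cocycle, vanishing on the $g_k$ and on the $\tau_v$ with $v\in\Sigma_0\setminus S$ is a further condition of bounded index. So the combinations $\sum n_\fa c_\fa$ that factor through $\Gamma_\Sigma$ form a subgroup of bounded index, which proves the claim.

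Let $\fa^1$ run through a class with representative $\fa^*$. Then $\tr B(c_{\fa^1}-c_{\fa^*},u')$ is a homomorphism $G_K\to\F_p$, unramified outside $\Sigma_0$ and the rational primes below $\fa^1$ and $\fa^*$. For $\fa^1\ne\fa^*$, its value on $g\tau_{\fa^1}g^{-1}$ is $\tr B(gu,u')$. This is non-zero for some $g$, because
\[
\tr B\Big(\prod_{j\in I}(1-\tau_{\fl_j^1})u,\,u'\Big)=B(u,u')\ne0 .
\]
These homomorphisms are therefore distinct. Their conductors and $\disc K$ are $t_a^{O(1)}$. For each fixed $\fa^0$, apply Lemma \ref{lem:sums}(a) to the sum over $\fa^1$ and $\fb$, absorbing the term $c_{\fa^*}-c_{\fa^0}$ into the coefficients. As the slots $a$ and $b$ are huge, the lemma follows.
\end{proof}

\subsection{The proof of Proposition \ref{prop:lattice}}
Fix large integers $D,m,k$, and consider the levels $d=d_0,d_0+4,\dots,d_0+4k$, where $d_0\in\{6,7\}$ and $(-1)^{d_0}=\epsilon$. Take $d_0+4k+2m$ special slots. Divide the $2m$ largest into two blocks of size $m$; the set $I$ will be taken among the others.

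Let $W_d(\chi)\subset Z_2(\chi)$ be the set of reductions of weak solutions of level $d$ with spread pattern. If an element of $Z_3(\chi)$ has pattern zero, dividing it by $\pi$ gives an element of $Z_2(\chi)$. Hence $|W_d(\chi)|\le|U(\chi)|^2$. For $\bar\xi\in W_d(\chi)$, let $\xi$ be the first weak solution above it, in a fixed ordering of the coordinate vectors. Fix $c$. For a spread pattern $(c,P)$ put
\[
f_P(s)=\Pi\cdot\E_o\Big[1_{|U(\chi)|\le D}\sum_{\substack{\bar\xi\in W_d(\chi)\\ \text{of pattern }(c,P)}}\be(\CT(\xi))\Big].
\]
By Lemma \ref{lem:first}(a), we have $\E_s|f_P|^4\le(C_1D^2)^4+o(1)$.

The set of spread patterns is invariant under translation at special slots. Translate $P$ by $u$ at a random slot of the first block, and by $u'$ at a random slot of the second. Two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:CS}
|\E_{P,s}f_P|^4\le\E_{a,a',b,b'}\,\E_{P,s}\,f_P\,\overline{f_{P+H}}\,\overline{f_{P+H'}}\,f_{P+H+H'},
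\end{equation}
with $a,a'$ in the first block and $b,b'$ in the second. The terms with $a=a'$ or $b=b'$ contribute $O(D^8/m)+o(1)$.

We claim that every other term is $o(1)$. Expand it as an average over $o_1,\dots,o_4$. The quadruples sharing a non-tiny rational prime form a negligible proportion, and may be dropped. Fix one of the remaining quadruples, and the special primes outside the grid. Partition the grid according to the groups of coordinate vectors of weak solutions, and of solutions of level $2$, for the four characters. On each part, the conditions $|U|\le D$ and the chosen vectors $\xi_i$ are constant. There are $e^{O(\omega^2)}$ possible groups. By M\"obius inversion on the lattice of subgroups, the indicator function of a part is a signed sum of $e^{O(\omega^3)}$ indicator functions of closed sets, on each of which the $\xi_i$ are weak solutions. Since $\omega=\log\log X$, Lemma \ref{lem:cancel} proves the claim.

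Put $n_d=\E_\chi\big[1_{|U(\chi)|\le D}\,|W_d(\chi)|\big]\le D^2$. By Lemma \ref{lem:CT}, the elements of $W_{d+4}(\chi)\subset W_d(\chi)$ have $\CT(\xi)=0$. Taking real parts, summing over $c$ and using \eqref{eq:CS}, we obtain
\[
n_{d+4}-(n_d-n_{d+4})\le O(D^2m^{-1/4})+o(1).
\]
Hence $n_{d_0+4k}\ll D^2(2^{-k}+m^{-1/4})+o(1)$. A solution of level $\infty$ with spread pattern gives an element of every $W_d(\chi)$. By Lemma \ref{lem:first}(b) and (c), the proportion of the box having a solution of level $\infty$ with primitive pattern is therefore
\[
O\big(D^{-1}+D^2(2^{-k}+m^{-1/4})\big)+o(1).
\]
Choosing first $D$, and then $m$ and $k$, makes this as small as we wish. \qed

\section{Zeroes of horizontal measures}
Let $\cH$ be a countable abelian group of exponent dividing $p^m$, and assume that $\mu_{p^m}\subset O$. We call a function $\nu:\cH\to O$ a \emph{measure} if its restriction to every finite subgroup is an $O$-linear combination of characters. These are the Fourier transforms of elements of $O[[\widehat\cH]]$. Products, pointwise limits and pull-backs of measures are measures.

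The next lemma is a weak form of the structure theorem of Kriz and Nordentoft \cite[Section 2]{KN}; see also \cite[Section 3]{FN}. We include a short proof.

\begin{lemma}\label{lem:zeroes}
If $\nu$ is a non-zero measure, there is a finite subgroup $M\subset\cH$ such that $\nu$ does not vanish identically on any coset of $M$.
\end{lemma}

\begin{proof}
Choose $e$ with $\nu\not\equiv0\pmod{\varpi^e}$. Taking a difference $\nu(\chi\mu)-\nu(\chi)$ multiplies each character occurring in $\nu$ by an element of $\varpi O$. So all $e$-fold differences vanish modulo $\varpi^e$. Take $j\ge0$ maximal such that some $j$-fold difference, in directions $\mu_1,\dots,\mu_j$, is non-zero modulo $\varpi^e$. That difference is a non-zero constant modulo $\varpi^e$, so $M=\langle\mu_1,\dots,\mu_j\rangle$ works.
\end{proof}

\section{Horizontal measures via determinants}\label{sec:measures}
Let $\cH(S,p^m)$ be the group of characters of $G_\Q$ of order dividing $p^m$ that are trivial at $S$. Let $\Lambda=O[[t]]$ be the Iwasawa algebra of the cyclotomic $\Z_p$-extension, with $t=0$ the trivial character.

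Let $T$ be a lattice in a balanced representation $V$ of $G_S$. Let $F$ be a real abelian $p$-extension with group $\Delta$, ramified only in $\Sigma\setminus S$. For $\mathcal A=O[\Delta]$ or $\Lambda[\Delta]$, put $M=T\otimes\mathcal A$, with the tautological action on $\mathcal A$. Define $C(M)$ and $C_0(M)$ as the mapping fibres of
\[
R\Gamma(G_\Sigma,M)\to\big(\tau_{\ge2}R\Gamma(G_\infty,T)\big)\otimes\mathcal A
\qquad\text{and}\qquad
C(M)\to\bigoplus_{\ell\in\Sigma,\ \ell\neq\infty}R\Gamma(G_\ell,M).
\]
The modification at $\infty$ matters only for $p=2$; it changes neither $H^1$ nor the cohomology after inverting $p$. Both complexes differ from compactly supported cohomology by perfect local complexes. So they are perfect and commute with base change. In terms of the Tate complex, the condition imposed at $\infty$ is $\tau_{\le1}$, which is its own orthogonal complement for lattices. Poitou--Tate duality \cite[Sections 5.7 and 6.9]{Ne} therefore gives
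\begin{equation}\label{eq:duality}
C_0(M^*(1))\cong C(M)^*[-3].
\end{equation}

\subsection{A measure detecting parity}
\begin{proposition}\label{prop:parity}
Let $V$ be a balanced representation of $G_S$. If $p=2$ and $V$ is symplectic, assume that $H^1_f(V)=0$. There is a measure $\nu$ on $\cH(S,p^m)$, with $\nu(1)\ne0$, such that $H^1_f(V\otimes\chi)=0$ whenever $\nu(\chi)\ne0$ and $V\otimes\chi$ is regular.
\end{proposition}

\begin{proof}
If $V\otimes\chi$ is symplectic, then $\chi^2$ is unramified everywhere, so $\chi^2=1$ and $V$ is symplectic. We can therefore take $\nu=1$ unless $p=2$ and $V$ is symplectic, and in that case only quadratic $\chi$ matter. After a ramified quadratic extension of $E$, we may choose $T$ self-dual. Let $F$ be multiquadratic and split at $S$, and let $M=T\otimes O[\Delta]$, so that $M\cong M^*(1)$.

By \eqref{eq:duality} we have $\det C_0(M)\cong\det C(M)$. This gives an $O[\Delta]$-basis of $\bigotimes_{\ell}\det R\Gamma(G_\ell,M)$. We construct a second basis locally. For $\ell\in S$ the complex is $R\Gamma(G_\ell,T)\otimes O[\Delta]$, and we use a fixed basis over $O$. For $\ell\notin S$ it is the fibre of the endomorphism
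\[
(1-\sigma,\ 1-n_\ell^{-1}\sigma)\quad\text{of}\quad[M\xrightarrow{\ \tau-1\ }M],\qquad n_\ell=1+\tau+\dots+\tau^{\ell-1}\in O[\Delta]^\times,
\]
where $\sigma$ is a Frobenius and $\tau$ generates tame inertia. It is acyclic after inverting $2$. The value $\chi(n_\ell)$ is $1$ if $\chi$ ramifies at $\ell$, and is $\ell$ otherwise. The eigenvalues of $\sigma$ come in pairs with product $\ell$, so
\[
\det(1-\sigma)/\det(1-n_\ell^{-1}\sigma)=n_\ell^{\dim V/2}.
\]
This is a unit, so the trivialization of the determinant given by acyclicity is an integral basis. Let $\varepsilon\in O[\Delta]^\times$ be the ratio of the global basis to the product of the local ones.

Suppose that $H^1_0(V\otimes\chi)=0$. Then $H^1(G_\Sigma,V\otimes\chi)$ is a maximal isotropic subspace $\cL_\chi$ of the quadratic space $H=H^1(G_p,V)$. After specializing at $\chi$ and inverting $2$, the only cohomology of $C$ is $\cL_\chi$, in degree $1$, and the only cohomology of $C_0$ is $H/\cL_\chi$, in degree $2$. Up to sign, \eqref{eq:duality} is the local pairing between them. So, up to a factor independent of $\chi$, the value $\varepsilon(\chi)$ is the coordinate of
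\[
e_1\wedge\dots\wedge e_g\wedge e_1'\wedge\dots\wedge e_g'\in\det H,
\]
where $(e_i)$ is a basis of $\cL_\chi$ and $(e_i')$ is the dual basis of $H/\cL_\chi$. An isometry multiplies this element by its determinant. Hence it takes opposite values on the two families of maximal isotropic subspaces. The family of $\cL_\chi$ is determined by the parity of $\dim(\cL_\chi\cap H^1_f(G_p,V))=\dim H^1_f(V\otimes\chi)$. Thus
\[
\varepsilon(\chi)=(-1)^{\dim H^1_f(V\otimes\chi)}\varepsilon(1).
\]

The element $1+\varepsilon/\varepsilon(1)$ has value $2$ at the trivial character. It vanishes at each $\chi$ for which $V\otimes\chi$ is regular with non-zero Selmer group. Given a finite subgroup of $\cH(S,2^m)$, apply this to its $2$-torsion and lift the element to the larger group ring. Exhausting $\cH(S,2^m)$ and passing to a pointwise convergent subsequence gives $\nu$.
\end{proof}

\subsection{A measure from Kato's zeta elements}
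Let $f$ be a newform of even weight $k$. In the notation of \cite{Ka}, let $V=V(f^*)(k/2)$, and let $T$ be Kato's lattice. We match Galois and Dirichlet characters so that $V\otimes\chi$ belongs to $f\otimes\chi$. The representation $V$ is pure of weight $-1$ at all primes (see \cite{Sa} for the prime $p$). Consequently it is balanced, the kernel of the dual exponential map is $H^1_f(G_p,V)$, and no Euler factor has a pole at the centre.

\begin{theorem}\label{thm:measure}
Suppose that $L(f,k/2)\ne0$ and that $S$ is large enough. There is a measure $\nu$ on $\cH(S,p^m)$, with $\nu(1)\ne0$, such that $L(f,\chi,k/2)\ne0$ whenever $\nu(\chi)\ne0$ and $H^1_f(V\otimes\chi)=0$.
\end{theorem}

We use the following results of Kato. Put $\mathbb T_F=T\otimes\Lambda[\Delta]$. Let $\bH^i_\chi$ be the cyclotomic Iwasawa cohomology of $V\otimes\chi$ over $\Z[1/p]$, a module over $\Lambda[1/p]$.
\begin{enumerate}[(K1)]
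\item If $L(f,k/2)\ne0$, then $H^1_f(V)=0$ \cite[Theorem 14.2]{Ka}.
\item The module $\bH^1_\chi$ is free of rank one and $\bH^2_\chi$ is torsion. There is a non-zero $\mathbf z_\chi\in\bH^1_\chi$ whose specialization at $t=0$ has non-zero dual exponential exactly when $L(f,\chi,k/2)\ne0$. The fractional ideal
\[
\mathfrak r_\chi=\ch(\bH^1_\chi/\mathbf z_\chi)\,\ch(\bH^2_\chi)^{-1}
\]
becomes integral on multiplication by the characteristic ideal of the local Iwasawa $H^2$ at $p$ \cite[Theorems 12.4 and 12.5(1)--(3)]{Ka}.
\item For $S$ large enough there are classes $z_{F,\Sigma}\in H^1(G_\Sigma,\mathbb T_F)$, compatible as $F$ varies, such that adding a prime $\ell$ to $\Sigma$ multiplies the class by the Euler factor $\mathcal P_\ell$ of $\mathbb T_F^*(1)$ \cite[Proposition 8.12 and Example 13.3]{Ka}. If $\chi$ is trivial at $S$, the $\chi$-component of $z_{F,\Sigma}$ is a non-zero constant multiple of
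\[
\mathcal E\cdot\prod_{\ell\in\Sigma\setminus S,\ \ell\nmid\cond\chi}\mathcal P_\ell(\chi)\cdot\mathbf z_\chi,
\]
where $0\neq\mathcal E\in\Lambda$ is independent of $\chi$.
\end{enumerate}
Here we use the integral classes attached to $\xi\in\mathrm{SL}_2(\Z)$ and auxiliary integers $c,d$, chosen so that the relevant modular symbol is non-zero \cite[Theorem 13.6]{Ka}. The last assertion of (K3) follows as in \cite[Lemma 13.10]{Ka}: both sides lie in a module of rank one, and their dual exponentials at $s=k-1$ are compared by \cite[Theorems 6.6, 9.7 and 12.5(1)]{Ka}. The factor $\mathcal E$ consists of the smoothing factors for $c,d$ and the Euler factors at the level. It does not depend on $\chi$ once $S$ contains the primes dividing $cd$ and the level.

By (K2), the free rank one $\Lambda[\Delta]$-module $\det^{-1}C(\mathbb T_F)$ embeds in $H^1(G_\Sigma,\mathbb T_F)\otimes_\Lambda\mathrm{Frac}\,\Lambda$. So $z_{F,\Sigma}$ equals $R_F$ times a basis, for some $R_F\in(\mathrm{Frac}\,\Lambda)[\Delta]$. Under big image hypotheses the integrality of such elements is known; see for instance \cite{BKS}. For other work on removing such hypotheses, see \cite{HiR}. The first case of the proof below follows \cite{CS,BT}.

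\begin{lemma}\label{lem:integral}
We have $R_F\in\Lambda_{(\varpi)}[\Delta]$.
\end{lemma}

\begin{proof}
The ring $\mathcal A=\Lambda_{(\varpi)}[\Delta]$ is local, with residue field $\kappa=\F((t))$. Put $\bar T=T/\varpi$ and $\mathbb W=\bar T\otimes\kappa$. No prime splits completely in the cyclotomic $\Z_p$-extension. Hence $\mathbb W$ and $\mathbb W^*(1)$ have no invariants under any $G_\ell$, the local complexes at $\ell\ne p$ are acyclic over $\mathcal A$, and the $\mathcal P_\ell$ are units of $\mathcal A$.

It follows that $\bar C=C(\mathbb T_F)\otimes^{\mathbf L}\kappa$ does not depend on $F$ or $\Sigma$. Its cohomology lies in degrees $1$ and $2$, with dimensions $e+1$ and $e$, say. The space $H^1(\bar C)$ is contained in $H^1(G_\Sigma,\mathbb W)$. By \eqref{eq:duality}, $H^2(\bar C)$ is dual to a space $Y\subset H^1(G_\Sigma,\mathbb W^*(1))$ of classes trivial at all finite places. Over $\mathcal A$ our complex is represented by a matrix $\mathsf A:\mathcal A^{e+1}\to\mathcal A^e$ with entries in the maximal ideal. The basis of the determinant corresponds, up to a unit, to the vector $\mathsf v$ of signed maximal minors. We must show that $z=z_{F,\Sigma}\in\ker\mathsf A$ lies in $\mathcal A\mathsf v$.

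Let $K_\infty=\Q(\bar T,\mu_{p^\infty})$. Some central element of $\Gal(K_\infty/\Q)$ acts on $\mathbb W$ by a scalar of infinite order, and on $\mathbb W^*(1)$ by its inverse. So these modules are not isomorphic, and for both of them restriction to $G_{K_\infty}$ is injective on $H^1$.

\emph{Case 1: $\bar T$ is not absolutely irreducible.} Then $\Q(\bar T,\mu_{2p})$ is a Galois $p$-extension of an imaginary abelian field. By \cite{FW,Iw}, the maximal unramified elementary abelian $p$-extension of $K_\infty$ is finite. An element of $Y$ therefore has finite image on $G_{K_\infty}$. This image is stable under a scalar of infinite order, so it is zero. Hence $e=0$ and there is nothing to prove.

\emph{Case 2: $\bar T$ is absolutely irreducible.} Fix $n\geq1$. For a prime $q\notin\Sigma$ with $q\equiv1\pmod{2p^n}$, let $\psi_q:G_\Q\to\Z/p^n$ be a surjection of conductor $q$. We claim that the maps $\psi_q\cup{}$ span $\mathrm{Hom}_\kappa(H^1(\bar C),H^2(\bar C))$.

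If not, there is a non-empty relation $\sum_i\langle\psi_q\cup x_i,y_i\rangle=0$ valid for all $q$, where the $x_i\in H^1(\bar C)$ are independent and so are the $y_i\in Y$. Scale them to be represented over $\F[[t]]$. When $q$ is added to $\Sigma$, the class $y_i$ acquires the local trivialization $(\sigma_q-1)^{-1}y_i(\sigma_q)$, and this is its only non-integral component. Modulo $\F[[t]]$ the pairing thus reduces to the local pairing at $q$, and the relation gives
\begin{equation}\label{eq:bounded}
\sum_i\langle x_i(\sigma_q),(\sigma_q-1)^{-1}y_i(\sigma_q)\rangle\in\F[[t]].
\end{equation}
Since $\mathbb W$ and $\mathbb W^*(1)$ are absolutely irreducible and distinct, the values of $((x_i),(y_i))$ on $G_{K_\infty}$ span $\bigoplus_i(\mathbb W\oplus\mathbb W^*(1))$. They form a group, so the non-degenerate quadratic form $\sum_i\langle x_i(g),y_i(g)\rangle$ is non-zero at some $g\in G_{K_\infty}$. By the Chebotarev density theorem we can let $\sigma_q\to g$. Then $\sigma_q-1$ acts by a non-zero scalar tending to $0$, which contradicts \eqref{eq:bounded}. This proves the claim.

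Choose $e(e+1)$ primes $q$ for which the maps $\psi_q\cup{}$ form a basis. Let $F'$ be the compositum of $F$ and the fields they cut out. The corresponding local ring is
\[
\mathcal A'=\mathcal A[u_q]_q/\big((1+u_q)^{p^n}-1\big)_q,
\]
with maximal ideal $\fm'$. The complex for $F'$ is represented by a matrix $\mathsf A'$ specializing to $\mathsf A$ at $u=0$. By (K3) there is a vector $z'\in\ker\mathsf A'$ specializing to a unit multiple of $z$. The coefficient of $u_q$ in $\mathsf A'$ reduces to $\pm\psi_q\cup{}$.

Let $\mathcal B=\widehat{\mathcal A}[[a_{ij}]]$ be the power series ring in the entries of a generic $e\times(e+1)$ matrix, with maximal ideal $\fm$. The map $a_{ij}\mapsto\mathsf A'_{ij}$ induces an isomorphism $\mathcal B/\fm^n\cong\mathcal A'/\fm'^n$, since it is surjective by the choice of the $q$ and both rings have the same length. By the Hilbert--Burch theorem, the kernel of the generic matrix is generated by its vector of minors $\mathsf v_{\mathcal B}$. By the Artin--Rees lemma, there is a constant $n_0$, depending only on $\mathcal B$, such that every vector killed modulo $\fm^n$ lies in $\mathcal B\mathsf v_{\mathcal B}+\fm^{n-n_0}\mathcal B^{e+1}$. Apply this to $z'$ and put $u=0$. We find that $z\in\mathcal A\mathsf v+\fm_{\mathcal A}^{n-n_0}\mathcal A^{e+1}$ for all large $n$. Krull's intersection theorem gives $z\in\mathcal A\mathsf v$.
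\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
Let $F$ correspond to a finite subgroup of $\cH(S,p^m)$, and let $\chi$ be one of its characters. Over $\Lambda[1/p]$, the element $R_F(\chi)$ generates the ratio of the characteristic ideals of $H^1/z_{F,\Sigma}$ and $H^2$, formed with $G_\Sigma$-cohomology. Passing from $\Z[1/p]$ to $G_\Sigma$ leaves $H^1$ unchanged. It multiplies the characteristic ideal of $H^2$ by those of the local Iwasawa $H^2$ at the primes $\ell\in\Sigma\setminus\{p\}$. For $\ell\notin S$ these are exactly the Euler factors in (K3). For $\ell\in S$ the local groups do not depend on $\chi$. So $R_F(\chi)$ generates $\mathcal E'\mathfrak r_\chi$, with $\mathcal E'\in(\mathrm{Frac}\,\Lambda)^\times$ independent of $\chi$ and $F$.

By (K2), there is a fixed non-zero $h\in\Lambda$ with $hR_F\in\Lambda[1/p][\Delta]$. Lemma \ref{lem:integral} then gives $hR_F\in\Lambda[\Delta]$. Enlarging $\Sigma$ multiplies the zeta element and the determinant by the same Euler factors. So $R_F(1)$ is independent of $F$ up to $\Lambda^\times$, and we rescale the basis to make it independent of $F$. Let $j=\ord_thR_F(1)$, and let $\nu_F\in O[\Delta]$ be the coefficient of $t^j$ in $hR_F$. Then $\nu_F(1)$ is a fixed non-zero number, and
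\begin{equation}\label{eq:ord}
\nu_F(\chi)\ne0\quad\Longrightarrow\quad\ord_t\mathfrak r_\chi\le\ord_t\mathfrak r_1 .
\end{equation}

Suppose that $H^1_f(V\otimes\chi)=0$. By \eqref{eq:PT}, the group $H^2(G_\Sigma,V\otimes\chi)$ vanishes, and $H^1(G_\Sigma,V\otimes\chi)$ is a line on which the dual exponential is injective. Thus $\bH^2_\chi$ vanishes at $(t)$, and $\ord_t\mathfrak r_\chi\geq0$ is the order of vanishing of $\mathbf z_\chi$ at $t=0$. By (K2), it is zero exactly when $L(f,\chi,k/2)\ne0$. By (K1) this applies to $\chi=1$, and gives $\ord_t\mathfrak r_1=0$. So \eqref{eq:ord} shows that $\nu_F$ vanishes at every $\chi$ with $H^1_f(V\otimes\chi)=0$ and $L(f,\chi,k/2)=0$. Let $F$ increase, and take for $\nu$ a pointwise limit of a subsequence of the $\nu_F$.
\end{proof}

\section{Applications to non-vanishing}

\subsection{Propagation to abelian extensions}
The following definition covers both of our applications.

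\begin{definition}\label{def:prop}
A set $\cN$ of finite order characters of $G_\Q$ \emph{propagates} if $1\in\cN$ and the following holds for every $\eta\in\cN$, every prime power $p^m$ and all large enough $S$. There are finitely many balanced $p$-adic representations $V$ of $G_S$, and a measure $\nu$ on $\cH(S,p^m)$ with $\nu(1)\ne0$, such that $\eta\chi\in\cN$ whenever $\nu(\chi)\ne0$ and all the $V\otimes\chi$ are regular.
\end{definition}

\begin{theorem}\label{thm:prop}
Suppose that $\cN$ propagates. Let $G$ be a non-trivial finite abelian group and $S_0$ a finite set of places. A positive proportion of the fields $F\in\mathcal F_G(X)$ split completely at $S_0$ and have all their characters in $\cN$. Moreover, for every $d\geq2$, the set $\cN$ contains $\gg X$ characters of order $d$ and conductor at most $X$.
\end{theorem}

\begin{proof}
Let $N_0\subset\cN$ be a finite group, and let $S$ be large, containing $S_0$ and the primes at which $N_0$ ramifies. Taking the union of the sets of representations and the product of the measures, we get data $\{V\}$ and $\nu$ as in Definition \ref{def:prop} which serve for all $\eta\in N_0$ at once.

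\emph{Step 1: there is $\chi\in\cH(S,p^m)$ of order $p^m$ with $N_0\langle\chi\rangle\subset\cN$.} As in \cite[Section 3]{FN}, consider the norm $\nu^{\mathrm{Nr}}(\chi)=\prod_{j=1}^{p^m}\nu(\chi^j)$. Let $M$ be the group given by Lemma \ref{lem:zeroes} for this measure.

We construct characters $\chi_1,\dots,\chi_m$ successively. At stage $e$, let $M_e$ be generated by $M$ and $\chi_1,\dots,\chi_{e-1}$, and let $S_e$ consist of $S$ and the primes at which $M_e$ ramifies. Apply Theorem \ref{thm:regular} with $r=1$, the set $S_e$, and the field $K_0$ generated by $\mu_{2p^m}$ and the $p^m$th roots of the primes in $S_e$. We get a character $\psi_e$ of order $p$ such that $V\otimes\mu\psi_e^j$ is regular for all $V$, all $\mu\in M_e$ and all $j$ prime to $p$. By the choice of $K_0$, there is a character $\chi_e$, trivial at $S_e$ and of the same conductor, with $\chi_e^{p^{m-e}}=\psi_e$.

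Choose $\chi\in M\chi_1\cdots\chi_m$ with $\nu^{\mathrm{Nr}}(\chi)\ne0$. It has order $p^m$. If $v_p(j)=m-e$ with $e\ge1$, then $\chi^j$ is an element of $M_e$ times a non-trivial power of $\psi_e$. So all the $V\otimes\chi^j$ are regular, and $N_0\chi^j\subset\cN$.

\emph{Step 2: one $G$-extension.} Apply Step 1 to the cyclic factors of prime power order of $G$ in turn. The characters obtained have coprime conductors. This gives a surjection $\phi_0:G_\Q\to G$, trivial at $S_0$, such that $N_0=\{\alpha\circ\phi_0\mid\alpha\in\widehat G\}$ lies in $\cN$.

\emph{Step 3: counting.} Let $p$ be the least prime dividing $|G|$, and identify $G[p]$ with $(\Z/p)^r$. Take $S$, $\{V\}$ and $\nu$ for this $N_0$, with $m=1$. Form $\cH_r$ with $K_0=\Q(\mu_p)$ and $\ell_0$ large. By Lemma \ref{lem:zeroes}, finitely many translates of the set
\[
\Big\{\phi\in\cH_r\ \Big|\ \prod_{\alpha\in\widehat G}\nu(\alpha\circ\phi)\ne0\Big\}
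\]
cover $\cH_r$. Translation changes conductors by a bounded factor, so by \eqref{eq:count} this set contains $\gg Y(\log Y)^{b(G)-1}$ elements of $\cH_r(Y)$. By Theorem \ref{thm:regular}, the same bound holds if we also require $V\otimes(\alpha\circ\phi)$ to be regular for all $V$ and all $\alpha$ that are non-trivial on $G[p]$.

For such $\phi$, all the characters $\alpha\circ(\phi_0+\phi)$ lie in $\cN$. Since $\phi$ is trivial wherever $\phi_0$ ramifies, $\phi_0+\phi$ is surjective. By the conductor-discriminant formula, the field it cuts out has absolute discriminant $\cond(\phi)^{1/a(G)}$ times a constant. Each field arises from at most $|\Aut G|$ elements $\phi$. Taking $Y\asymp X^{a(G)}$ and comparing with \eqref{eq:wright} proves the first assertion. For the second, take $G=\Z/d$. Then $b(G)=1$, and the conductor of $\phi_0+\phi$ is a constant multiple of $\cond\phi$.
\end{proof}

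\subsection{Simultaneous non-vanishing}
\begin{proof}[Proof of Theorem \ref{thm:L}]
Let $\cN$ be the set of characters $\eta$, of conductor prime to the levels, with $\prod_iL(f_i,\eta,k_i/2)\ne0$. Given $\eta\in\cN$ and $p^m$, let $V_i$ be the representation of the newform $f_i\otimes\eta$. By (K1) we have $H^1_f(V_i)=0$. Let $\nu$ be the product over $i$ of the measures of Proposition \ref{prop:parity} and Theorem \ref{thm:measure}. If $\nu(\chi)\ne0$ and all the $V_i\otimes\chi$ are regular, the first result gives $H^1_f(V_i\otimes\chi)=0$, and the second then gives $\eta\chi\in\cN$. So $\cN$ propagates, and Theorem \ref{thm:prop} applies.
\end{proof}

\section{Arithmetic applications}
Let $A/\Q$ be an abelian variety. By Ribet \cite{Ri}, the torsion subgroup of $A(\Q^{\mathrm{ab}})$ is finite. Let $S_0$ contain $\infty$ and the primes ramified in its field of definition. If an abelian field $F$ splits completely at $S_0$ and $A(F)$ is finite, then $A(F)=A(\Q)$.

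\begin{proof}[Proof of Theorem \ref{thm:main}]
We first check that the absolutely irreducible constituents of $V_p(A)\otimes E$ are balanced. By Faltings' theorem, they are cut out by idempotents of $\mathrm{End}_\Q(A)\otimes E$. They are de Rham. The condition on invariants holds because $A$ and its dual have finite torsion over every non-archimedean local field. We have $H^1_f(G_p,V_p(A))\cong\mathrm{Lie}(A)\otimes\Q_p$. Both eigenspaces of complex conjugation on $H_1(A(\mathbb C),\Q)$ are isomorphic to $\mathrm{Lie}(A)$ as $\mathrm{End}_\Q(A)$-modules, as one sees after tensoring with $\mathbb R$. This gives the required dimensions.

Let $\cN$ be the set of even characters $\eta$, unramified at $2$ and at the primes of bad reduction, such that:
\begin{itemize}
\item the $\eta$-part of $A(\Q^{\mathrm{ab}})\otimes\overline\Q$ is zero;
\item if $\eta^2=1$, then $H^1_f(V_2(A)\otimes\eta)=0$.
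\end{itemize}
The hypothesis gives $1\in\cN$. For $\eta\in\cN$ and a prime power $p^m$, let $V$ run over the constituents of $V_p(A)\otimes\eta$. If $p=2$ and some $V$ is symplectic, then $\eta^2$ is unramified everywhere. So $\eta^2=1$ and $H^1_f(V)=0$. Proposition \ref{prop:parity} therefore applies to each $V$; let $\nu$ be the product of the resulting measures.

Suppose that $\chi\neq1$, that $\nu(\chi)\ne0$, and that all the $V\otimes\chi$ are regular. Then $H^1_f(V_p(A)\otimes\eta\chi)=0$. By Kummer theory the $(\eta\chi)^{-1}$-part of $A(\Q^{\mathrm{ab}})\otimes\overline\Q$ vanishes, and so does the conjugate $\eta\chi$-part. The characters $\eta$ and $\chi$ have coprime conductors, so $(\eta\chi)^2=1$ forces $p=2$. The second condition thus holds as well, and $\eta\chi\in\cN$.

Hence $\cN$ propagates. If all characters of $F$ lie in $\cN$, then $A(F)$ is finite. Theorem \ref{thm:prop} now gives the lower bound, and the upper bound is \eqref{eq:wright}.
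\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:modular}]
We have $L(A,s)=\prod_iL(f_i,s)$ for a Galois stable family of newforms $f_i$ of weight $2$, and $L(f_i,1)\ne0$ for all $i$. Apply Theorem \ref{thm:L}(i), requiring $S_0$ and the primes of bad reduction to split. For the resulting fields, $L(A/F,1)=\prod_{i,\chi}L(f_i,\chi,1)\ne0$. By \cite[Corollary 14.3]{Ka} the group $A(F)$ is finite, and so $A(F)=A(\Q)$.
\end{proof}

\end{document}
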